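\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\RG}{\mathbb{R}_{\mathcal G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Prop}[defn]{Proposition}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{fact}[defn]{Fact}
\newtheorem*{claim}{Claim}
\newtheorem*{corx}{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\title{An Ax-Schanuel theorem for the Gamma function}
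\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We combine differential algebra and o-minimality to answer two questions about Euler's Gamma function:
\begin{itemize}
\item[(1)] Which algebraic relations can hold between arbitrary holomorphic functions $f_1,\ldots,f_n$ and the values at $f_1,\ldots,f_n$ of $\Gamma$ and its derivatives?
\item[(2)] Can functions built from $\Gamma$ by composition or inversion share an algebraic differential relation?
\end{itemize}
We prove the Ax-Schanuel inequality for $\Gamma$, with all its derivatives and jointly with the exponential function. The hypothesis on the arguments is necessary and sufficient: it only rules out the effect of the translation, reflection and multiplication formulas.

As applications, we obtain a form of H\"older's theorem for differentially algebraic arguments, the differential independence of the iterates of $\Gamma$, and that of the branches of its inverse.
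\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Gamma function satisfies three classical functional equations:
\begin{gather*}
\Gamma(z+1)=z\Gamma(z),\qquad \Gamma(z)\Gamma(1-z)=\frac{\pi}{\sin \pi z},\\
\prod_{k=0}^{N-1}\Gamma\Big(z+\frac kN\Big)=(2\pi)^{\frac{N-1}2}N^{\frac12-Nz}\,\Gamma(Nz).
\end{gather*}
This article is concerned with the following problems.
\begin{itemize}
\item[(1)] Do these equations account for all the {\em unexpected algebraic relations} between holomorphic functions $f_1,\ldots,f_n$ and the functions $\Gamma^{(k)}(f_i)$?
\item[(2)] Are the functions obtained from $\Gamma$ by composition or inversion {\em differentially independent}?
\end{itemize}
Some relations are to be expected, since one can impose $n-1$ equations on $n$ unknown functions of one variable and solve them by the implicit function theorem. Problem (1) asks when one more equation can hold. It is the Ax-Schanuel problem for $\Gamma$, and its solution also settles the instances of (2) listed below.

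\subsection{Some history} For the exponential function, problem (1) was solved by Ax \cite{Ax}. Analogues of his theorem are known for the $j$-function \cite{PT}, for Shimura varieties \cite{MPT} and for a large class of flat connections \cite{BCFN}. In all these cases the function satisfies an algebraic differential equation, and the proofs depend on it. H\"older \cite{Holder} showed that $\Gamma$ satisfies no such equation.

The results known for $\Gamma$ restrict the shape of the arguments. Difference Galois theory gives the differential independence of translates $\Gamma(z+c_i)$ with the $c_i$ distinct modulo $\Z$, see \cite{Hardouin,HS}. Di Vizio and Pellarin \cite{DVP} replaced the $c_i$ by functions algebraic over the field of $1$-periodic meromorphic functions. Their independence statement holds over that field, so it is not contained in ours. Eterovi\'c and Padgett \cite{EP} proved existence results for systems of equations involving $\Gamma$, and Eterovi\'c, Padgett and Zhao \cite{EPZ} classified its bialgebraic varieties. To our knowledge, the Ax-Schanuel inequality for unrestricted arguments was open, even without derivatives.

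\subsection{The Ax-Schanuel inequality} Let $f_1,\ldots,f_n$ be nonconstant holomorphic functions on a domain $U\subset\C^e$. We call $f_i$ and $f_j$ {\em equivalent} if $f_i=af_j+b$ for some $a\in\Q^\ast$ and $b\in\Q$. The members of an equivalence class can be written, for a suitable function $h$, as
\begin{equation}\label{eq-class}
f_i=n_ih+r_i \text{ with } n_i\in\Z\setminus\{0\} \text{ and } r_i\in\Q .
\end{equation}
We attach to them the arithmetic progressions $A_i=\{x\in\Q\mid n_ix+r_i\in\Z\}$.
\begin{quote}
The functions $f_1,\ldots,f_n$ are {\em $\Gamma$-independent} if they are nonconstant and, in each equivalence class, the indicator functions of the $A_i$ are linearly independent over $\Q$.
\end{quote}
A different choice of $h$ moves all the $A_i$ by one affine bijection of $\Q$, so the condition does not depend on $h$. Pairwise inequivalent nonconstant functions are $\Gamma$-independent, and so are $z$ and $2z$. The families $(z,z+1)$, $(z,1-z)$ and $(z,z+\frac12,2z)$ are not. We write $\rk$ for the generic rank of the Jacobian matrix of a tuple of functions.

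\begin{thmx}\label{thmA}
Let $f_1,\ldots,f_n,g_1,\ldots,g_s$ be holomorphic functions on a domain $U\subset\C^e$. Assume that the $f_i$ are $\Gamma$-independent and that the $g_l$ are $\Q$-linearly independent modulo $\C$. Then for every $m\geq1$,
$$\td\Big(f_i,\ \Gamma^{(k)}(f_i),\ g_l,\ e^{g_l}\ :\ i\leq n,\ 0\leq k<m,\ l\leq s\ \Big/\ \C\Big)\ \geq\ nm+s+\rk(f,g).$$
Conversely, if the $f_i$ are nonconstant but not $\Gamma$-independent, the inequality fails for all large $m$.
\end{thmx}

For $m=1$ and $s=0$, this reads
$$\td\big(f_1,\ldots,f_n,\Gamma(f_1),\ldots,\Gamma(f_n)/\C\big)\geq n+\rk(f).$$
Concerning problem (2), we obtain:

\begin{corx}[Corollaries \ref{cor-Holder}, \ref{cor-iterates} and \ref{cor-inverse}]
Each of the following families is differentially independent over $\C(z)$:
\begin{itemize}
\item[(i)] $\Gamma(f_1),\ldots,\Gamma(f_n)$, for $\Gamma$-independent differentially algebraic functions $f_i$,
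\item[(ii)] the iterates $\Gamma,\ \Gamma\circ\Gamma,\ \Gamma\circ\Gamma\circ\Gamma,\ldots$,
\item[(iii)] any distinct solutions $W_1(z),\ldots,W_n(z)$ of the equation $\Gamma(w)=z$.
\end{itemize}
\end{corx}

\subsection{Relation with exponential algebraicity} Our starting point is the method of Jaoui and Kirby \cite{JK}, which builds on \cite{Ax,Rosenlicht}. They study an extension of differential fields through its module of K\"ahler differentials with the Lie derivative. The {\em exponential forms} $de^g/e^g-dg$ are horizontal, so everything constructed from the exponential function contributes a trivial differential module.

We use this to {\em discard} the exponential function. Problem (1) becomes a question of linear independence over a ring of differential operators, and for this question horizontal forms can be ignored. Let $\psi=\Gamma'/\Gamma$. We may then replace $\Gamma(z)$ by $\psi'(z)$, and $\psi'(z)$ by $\psi'(1-z)$, separately in each variable. The first of these two functions is well behaved in the right half-plane and the second in the left half-plane. A maximal counterexample to Theorem \ref{thmA} therefore has well-behaved equations in every direction at infinity, and we show that this makes it algebraic.

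Write $z^{+1}=z$ and $z^{-1}=1-z$ when the exponent is a sign $\eps_i$. For $\eps\in\{\pm1\}^n$, set
$$\mathcal R_\eps=\C\big[z_i,\ \psi^{(k)}(z_i^{\eps_i})\ :\ i\leq n,\ k\geq1\big].$$
This is a ring of holomorphic functions on $\mathcal O=(\C\setminus\Z)^n$.

\begin{thmx}\label{thmB}
Let $X\subset\C^n$ be an irreducible closed analytic set on which no coordinate is constant. Assume that for every $\eps$, the set $X\cap\mathcal O$ is an irreducible component of the zero set of finitely many elements of $\mathcal R_\eps$. Then $X$ is algebraic.
\end{thmx}

Theorem \ref{thmB} plays the role that the definable Chow theorem \cite{PStar} has in \cite{PT,MPT}. That theorem cannot be applied here. On a sector around the imaginary axis, $\psi'$ is definable in no o-minimal structure, because $\psi'(z)+\overline{\psi'(1-\bar z)}=\pi^2/\sin^2\pi z$. We work instead with holomorphic germs which are definable on {\em one side} of a given direction. They form a quasianalytic class, to which we adapt the normalization procedure of \cite{BM,RSW,RS}.

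It remains to treat algebraic arguments. This is a local problem over the field $\C(\{t\})$ of convergent Laurent series.

\begin{thmx}\label{thmC}
Let $f_1,\ldots,f_n\in\C(\{t\})$ be $\Gamma$-independent, each with a pole at $t=0$. Then the functions $\psi^{(k)}(f_i)$, for $i\leq n$ and $k\geq1$, are algebraically independent over $\C(\{t\})$.
\end{thmx}

The proof shows that the Stokes phenomenon preserves algebraic relations. This principle comes from Ramis's density theorem, see \cite[Chapter 8]{vdPS}, and it was used for transcendence over convergent series in \cite{RSS}.

\section{Preliminaries on contact forms}

We set $\ee(z)=\exp(2\pi\sqrt{-1}\,z)$. Differentiating the reflection formula gives, for $k\geq1$,
\begin{equation}\label{eq-reflection}
(-1)^k\psi^{(k)}(1-z)-\psi^{(k)}(z)=\frac{d^k}{dz^k}\big(\pi\cot\pi z\big)=c_k(\ee(z)).
\end{equation}
Here $c_k$ is a rational function which vanishes at $0$ and $\infty$ and whose only pole is at $1$. The polar part of $c_k(\ee(z))$ at an integer $a$ is $(-1)^kk!\,(z-a)^{-k-1}$.

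Throughout this section, $f=(f_1,\ldots,f_n)$ is a tuple of nonconstant holomorphic functions on a domain $U\subset\C^e$, and $M$ is the field of meromorphic functions on $U$. Fix a constant vector field $\partial$ with $\partial f_i\neq0$ for all $i$.

\subsection{The differential module of contact forms} Let $\Omega=\Omega^1(M/\C)$ be the space of K\"ahler differentials. The transcendence degree of a tuple from $M$ is the dimension of the $M$-span of its differentials. The Lie derivative
$$\mathcal L_\partial(a\,db)=\partial a\cdot db+a\cdot d(\partial b)$$
makes $\Omega$ a left module over the ring $\D=M[\partial]$ of differential operators. Measuring differential transcendence by ranks over $\D$ goes back to Johnson \cite{Johnson}.

\begin{defn}
For $\varphi$ meromorphic on $\C$, the {\em contact form} of $\varphi$ at $f_i$ is
$$\omega_\varphi(f_i)=d\big(\varphi(f_i)\big)-\varphi'(f_i)\,df_i\in\Omega .$$
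The {\em exponential form} of a holomorphic function $g$ is $\eta(g)=de^g/e^g-dg$.
\end{defn}

A direct computation gives
\begin{equation}\label{eq-Lie}
\mathcal L_\partial\,\omega_\varphi(f_i)=\partial f_i\cdot\omega_{\varphi'}(f_i)\quad\text{and}\quad\mathcal L_\partial\,\eta(g)=0 .
\end{equation}
Both kinds of forms lie in the kernel of the $M$-linear map $\Omega\to M^e$ which sends $da$ to the gradient of $a$.

\begin{fact}[{\cite[proof of Theorem 3]{Ax}}]\label{fact-Ax}
If $g_1,\ldots,g_s$ are $\Q$-linearly independent modulo $\C$, then $\eta(g_1),\ldots,\eta(g_s)$ are $M$-linearly independent.
\end{fact}

\begin{lem}\label{lem-dichotomy}
Let $\varphi_1,\ldots,\varphi_n$ be meromorphic on $\C$, and let $T_m$ be the transcendence degree over $\C$ of the $f_i$ and the $\varphi_i^{(k)}(f_i)$ with $0\leq k<m$.
\begin{itemize}
\item[(a)] If the forms $\omega_{\varphi_i}(f_i)$ are $\D$-linearly independent, then $T_m\geq nm+\rk(f)$ for all $m$.
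\item[(b)] Otherwise, $T_m\leq(n-1)m+O(1)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\omega_{i,k}$ be the contact form of $\varphi_i^{(k)}$ at $f_i$. By (\ref{eq-Lie}), $\omega_{i,k}$ is obtained from $\omega_{i,0}$ by an operator of order exactly $k$. So the $\omega_{i,0}$ are $\D$-linearly independent if and only if all the $\omega_{i,k}$ are $M$-linearly independent. Moreover $T_m$ is the dimension of the span $E_m$ of the $df_i$ and the $\omega_{i,k}$ with $k<m$.

In case (a), the map $E_m\to M^e$ has rank $\rk(f)$ and its kernel contains $nm$ independent forms.

In case (b), take a nontrivial $M$-linear relation between the $\omega_{i,k}$. Say that its highest order $k_0$ occurs for $i=1$. Applying $\mathcal L_\partial$ repeatedly, we express each $\omega_{1,k}$ with $k\geq k_0$ in terms of the $\omega_{1,k'}$ with $k'<k$ and the $\omega_{i,k'}$ with $i\neq1$ and $k'\leq k$. Hence $\dim E_m\leq n+k_0+(n-1)m$.
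\end{proof}

\subsection{Discarding the exponential forms}

\begin{defn}
The tuple $f$ is {\em degenerate} if $\omega_\Gamma(f_1),\ldots,\omega_\Gamma(f_n)$ are $\D$-linearly dependent. For $\eps\in\{\pm1\}^n$, we set
$$T^\eps_m(f)=\td\big(f_i,\ \psi^{(k)}(f_i^{\eps_i})\ :\ i\leq n,\ 1\leq k\leq m\ \big/\ \C\big).$$
\end{defn}

\begin{Prop}\label{prop-signs}
For each $\eps$, the following are equivalent:
\begin{itemize}
\item[(i)] $f$ is degenerate,
\item[(ii)] $T^\eps_m(f)<nm+\rk(f)$ for some $m$,
\item[(iii)] $T^\eps_m(f)\leq(n-1)m+O(1)$.
\end{itemize}
\end{Prop}

\begin{proof}
The ring $\D$ is an Ore domain. Let $\mathcal K$ be its skew field of fractions. Elements of $\Omega$ are $\D$-linearly independent if and only if their images in $\mathcal K\otimes_\D\Omega$ are $\mathcal K$-linearly independent. We have
$$\mathcal L_\partial\Big(\frac{\omega_\Gamma(f_i)}{\Gamma(f_i)}\Big)=\partial f_i\cdot\omega_\psi(f_i)\quad\text{and}\quad\mathcal L_\partial\,\omega_\psi(f_i)=\partial f_i\cdot\omega_{\psi'}(f_i),$$
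so the images of $\omega_\Gamma(f_i)$ and $\omega_{\psi'}(f_i)$ have the same $\mathcal K$-span. By (\ref{eq-reflection}),
$$\omega_{\psi'}(f_i)+\omega_{\psi'}(1-f_i)=-c_1'(\ee(f_i))\,\ee(f_i)\cdot\eta\big(2\pi\sqrt{-1}\,f_i\big).$$
The right-hand side has image zero by (\ref{eq-Lie}). So $f$ is degenerate if and only if the forms $\omega_{\psi'}(f_i^{\eps_i})$ are $\D$-linearly dependent. We conclude by Lemma \ref{lem-dichotomy}.
\end{proof}

In particular, degeneracy depends neither on $\partial$ nor on a shrinking of $U$.

\begin{lem}\label{lem-converse}
If $f$ is not $\Gamma$-independent, then $f$ is degenerate.
\end{lem}

\begin{proof}
Take a class as in (\ref{eq-class}) and a nontrivial relation $\sum\lambda_i\mathbf 1_{A_i}=0$. Replacing $f_i$ by $1-f_i$ changes neither $A_i$ nor degeneracy, so we may assume that all $n_i>0$. The partial fraction expansion of $\psi'$ gives
$$n_i^2\,\psi'(n_ix+r_i)=\sum_{a\in A_i,\ a\leq-r_i/n_i}\frac1{(x-a)^2}.$$
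In the sum $\sum\lambda_in_i^2\psi'(n_ix+r_i)$, all but finitely many terms cancel. This sum is therefore a rational function $\rho(x)$, and
$$\sum\lambda_in_i^2\,\omega_{\psi'}(f_i)=d(\rho(h))-\rho'(h)\,dh=0.$$
By Lemma \ref{lem-dichotomy} and Proposition \ref{prop-signs}, $f$ is degenerate.
\end{proof}

\section{Relation with the o-minimal structure $\RG$}

In this section we prove Theorem \ref{thmB}. Definable means definable with parameters in the structure $\RG$ of multisummable series, with $\C$ identified with $\R^2$.

\begin{fact}\label{fact-RG}\text{ }
\begin{itemize}
\item[(a)] The structure $\RG$ is o-minimal and polynomially bounded, and it defines the restricted analytic functions \cite{DS}. In particular, a definable function of $s>0$ which is $O(s^N)$ at $0$ for all $N$ vanishes near $0$, see \cite{Miller}.
\item[(b)] Let $\mu(z)=\log\Gamma(z)-(z-\frac12)\log z+z-\frac12\log2\pi$. For every $\alpha<\pi/2$, the restriction of $\mu$ to $\{|z|>R,\ |\arg z|<\alpha\}$ is definable for large $R$, see \cite{DS,PSp}.
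\end{itemize}
\end{fact}

Since $\psi'(z)=1/z+1/(2z^2)+\mu''(z)$, the functions $\psi^{(k)}$ with $k\geq1$ are definable on the same sectors. By Stirling's formula, each of them has an asymptotic series $\widehat\psi_k(z)\in\C[[1/z]]$ on every sector $|\arg z|\leq\alpha<\pi$.

\subsection{One-sided germs} For $p,q\geq0$, $\theta\in\R^p$ and $0<\delta<1$, consider the convex domain
$$D(\theta,\delta)=\{(y,w)\in\C^p\times\C^q\ \mid\ 0<|y_i|<\delta,\ |\arg y_i-\theta_i|<\delta,\ |w_j|<\delta\}.$$
We call the $y_i$ {\em sector variables} and the $w_j$ {\em disc variables}.

\begin{defn}
The ring $\A=\A_{p,q,\theta}$ consists of the germs, as $\delta\to0$, of holomorphic functions $F$ on some $D(\theta,\delta)$ such that:
\begin{itemize}
\item[(i)] $F$ and each of its partial derivatives of any order are bounded,
\item[(ii)] whenever $\theta_i<\theta_i'<\theta_i+\delta$ for all $i$, the restriction of $F$ to $D(\theta',\delta')$ is definable for some $\delta'>0$.
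\end{itemize}
\end{defn}

By (i), $F$ and its derivatives are Lipschitz and extend to the closure of $D(\theta,\delta)$. So $F$ has a Taylor series $\widehat F\in\C[[y,w]]$, and $F$ is a unit if and only if $F(0)\neq0$. The ring $\A$ contains the convergent power series. It is stable under partial derivatives, and setting a variable equal to zero gives an element of the corresponding ring in the other variables. By Fact \ref{fact-RG} and Cauchy's estimates,
\begin{equation}\label{eq-psi}
\psi^{(k)}(1/y)\in\A_{1,0,\theta}\quad\text{for } k\geq1 \text{ and } -\pi/2\leq\theta<\pi/2 .
\end{equation}
The purpose of the one-sided condition (ii) is to allow the value $\theta=-\pi/2$.

\begin{lem}\label{lem-class}
Let $F\in\A$.
\begin{itemize}
\item[(a)] If $\widehat F=0$, then $F=0$.
\item[(b)] If $\widehat F$ is divisible by a monomial, then so is $F$ in $\A$.
\item[(c)] If $F(0)=0$ and $\frac{\partial F}{\partial w_q}(0)\neq0$, there is a germ $a$ of the same class in the other variables with $a(0)=0$ and $F(y,w_1,\ldots,w_{q-1},a)=0$.
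\end{itemize}
\end{lem}

\begin{proof}
(a) Take $D(\theta',\delta')$ as in (ii) and a point $x$ in it. The function $s\mapsto F(sx)$ on $(0,1]$ is definable and is $O(s^N)$ for all $N$. It vanishes near $0$, and it is analytic, so $F(x)=0$. Thus $F$ vanishes on an open subset of a connected domain.

(b) It is enough to divide by one variable $x_k$. By (a), $F$ vanishes on $x_k=0$. Hence $F/x_k=\int_0^1\frac{\partial F}{\partial x_k}(\ldots,sx_k,\ldots)\,ds$, which gives (i). Condition (ii) is clear.

(c) By Rouch\'e's theorem, $F$ has a unique small zero $w_q=a$ when the other variables lie in a small enough domain. The function $a$ is holomorphic and tends to $0$ at the origin. Implicit differentiation gives (i), and uniqueness gives (ii).
\end{proof}

A {\em substitution} from $(p',q',\theta')$ to $(p,q,\theta)$ is a tuple $\phi$ of $p+q$ elements of $\A_{p',q',\theta'}$ which vanish at $0$, such that for $i\leq p$
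$$\phi_i=(y')^{\alpha_i}u_i,\quad\text{with } \alpha_i\in\N^{p'}\setminus\{0\},\ u_i\text{ a unit, and }\theta_i\equiv\alpha_i\cdot\theta'+\arg u_i(0)\bmod2\pi .$$

\begin{lem}\label{lem-subst}
If $\phi$ is a substitution and $F\in\A_{p,q,\theta}$, then $F\circ\phi\in\A_{p',q',\theta'}$.
\end{lem}

\begin{proof}
Given $\delta$, the map $\phi$ sends $D(\theta',\delta')$ into $D(\theta,\delta)$ for small $\delta'$, and (i) follows from the chain rule. Let $\theta''$ be slightly larger than $\theta'$ in every coordinate. As the $\alpha_i$ are nonzero with nonnegative entries, the numbers $\tilde\theta_i=\theta_i+\alpha_i\cdot(\theta''-\theta')$ are slightly larger than the $\theta_i$. So $F$ is definable on some $D(\tilde\theta,\tilde\delta)$. For small $\delta''$, the map $\phi$ is definable on $D(\theta'',\delta'')$ and sends it into $D(\tilde\theta,\tilde\delta)$.
\end{proof}

\subsection{Normalization along a point} Fix an ultrapower ${}^\ast\C$ of $\C$. Let $v$ be its natural valuation: $v(a)\geq0$ if $a$ is finite, and $v(a)>0$ if $a$ is infinitesimal. The value group is an ordered $\Q$-vector space.

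A {\em point} of type $(p,q,\theta)$ is a tuple $x=(y,w)$ of infinitesimals such that each $y_i$ is nonzero and has argument infinitely close to $\theta_i$. Such a point lies in ${}^\ast D(\theta,\delta)$ for every $\delta$, so $F(x)$ makes sense for $F\in\A$.

\begin{defn}
A {\em chart at $x$} is a substitution $\phi$ which is an immersion on some $D(\theta',\delta')$, together with a point $x'$ such that $\phi(x')=x$. A germ $F\in\A$ is {\em normal} if $F=0$ or $F=y^\alpha u$ with $u$ a unit.
\end{defn}

Charts can be composed, they never increase the number of variables, and they preserve normality. The following operations are charts:
\begin{itemize}
\item[(C1)] deleting a disc variable which is zero at $x$, or turning a disc variable which is nonzero at $x$ into a sector variable,
\item[(C2)] a linear change of the disc variables, or a translation of $w_q$ by a germ in the other variables which vanishes at $0$,
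\item[(C3)] the substitution $w_q=y^\nu(c+w_q')$, where $\nu\in\N^p\setminus\{0\}$ and $w_q/y^\nu$ is finite at $x$ with standard part $c$.
\end{itemize}
A fourth kind comes from a lemma on ordered groups going back to Zariski.

\begin{fact}[\cite{Elliott}]\label{fact-Perron}
In a totally ordered abelian group, every finite set of nonnegative elements lies in the monoid generated by finitely many $\Q$-linearly independent positive elements.
\end{fact}

\begin{lem}\label{lem-toric}
Let $x=(y,w)$ be a point, and let $S\subset\Q^p$ be a finite set with $\gamma\cdot v(y)\geq0$ for $\gamma\in S$. After reordering the $y_i$, there is a chart at $x$ which leaves $w$ unchanged and has the form
$$y_i=(y')^{\alpha_i}\ \ (i\leq p'),\qquad y_i=(y')^{\alpha_i}(c_i+w_i')\ \ (p'<i\leq p).$$
Here $c_i\in\C^\ast$ and $\alpha_1,\ldots,\alpha_{p'}$ are linearly independent. For $\gamma\in S$, the vector $\gamma\alpha:=\sum\gamma_i\alpha_i$ lies in $\N^{p'}$, and it is zero if and only if $\gamma\cdot v(y)=0$.
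\end{lem}

\begin{proof}
Apply Fact \ref{fact-Perron} to the $v(y_i)$ and the $\gamma\cdot v(y)$, inside the $\Q$-span of the $v(y_i)$. We get a basis $\lambda=(\lambda_1,\ldots,\lambda_{p'})$ of positive elements, with $v(y_i)=\alpha_i\cdot\lambda$ and $\alpha_i\in\N^{p'}\setminus\{0\}$. Reorder so that $\alpha_1,\ldots,\alpha_{p'}$ are independent, and solve the first $p'$ equations for $y'$ in ${}^\ast\C$. Then $v(y')=\lambda$. For $i>p'$, the quotient $y_i/(y')^{\alpha_i}$ has valuation zero, and we let $c_i$ be its standard part.

In logarithmic coordinates, the Jacobian matrix is block triangular with invertible diagonal blocks, so this is a chart. The last assertion follows from $\gamma\cdot v(y)=\gamma\alpha\cdot\lambda$.
\end{proof}

\begin{Prop}\label{prop-normal}
For every point $x$ and all $F_1,\ldots,F_l\in\A$, there is a chart $\phi$ at $x$ such that every $F_j\circ\phi$ is normal.
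\end{Prop}

\begin{proof}
We argue by induction on the number $p+q$ of variables, the case $p+q=0$ being trivial. Since charts preserve normality, it is enough to treat one germ $F\neq0$. We keep the same names for germs and variables after applying a chart.

\begin{claim}
The conclusion holds if $q\geq1$ and $F(0,\ldots,0,w_q)$ has finite order $d$.
\end{claim}

\begin{proof}[Proof of the claim]
We use induction on $d$. If $d=0$, then $F$ is a unit. Let $d\geq1$. By Lemma \ref{lem-class} (c) and (C2), we may assume that $\partial^{d-1}F/\partial w_q^{d-1}$ vanishes on $w_q=0$. By Lemma \ref{lem-class} (b),
$$F=u\,w_q^d+\sum_{k\leq d-2}a_k\,w_q^k,$$
where $u$ is a unit, and the $a_k$ do not depend on $w_q$ and vanish at $0$. By the induction on the number of variables, a chart in the other variables makes all the $a_k$ normal. If they are all zero, we conclude by (C1).

Otherwise, write the nonzero ones as $y^{\beta_k}$ times a unit. Choose $k_0$ for which $\beta_k\cdot v(y)/(d-k)$ is least. Apply Lemma \ref{lem-toric} to $\beta_{k_0}/(d-k_0)$ and to the differences $\beta_k/(d-k)-\beta_{k_0}/(d-k_0)$. We then have
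$$a_k=y^{(d-k)\nu}b_k,\quad\text{with }\nu\in\N^p\setminus\{0\},\ b_k\in\A\text{ and } b_{k_0}\text{ a unit.}$$

Suppose that $w_q/y^\nu$ is finite at $x$, with standard part $c$. After (C3) we have $F=y^{d\nu}G$, and the restriction of $G$ to the $w_q'$-axis is $P(c+w_q')$, where
$$P(T)=u(0)T^d+\sum_{k\leq d-2}b_k(0)T^k .$$
This polynomial has no term in $T^{d-1}$ and is not a monomial, so it has no root of multiplicity $d$. The induction on $d$ applies to $G$.

Suppose instead that $y^\nu/w_q$ is infinitesimal at $x$. Make $w_q$ a sector variable, and apply Lemma \ref{lem-toric} to the exponent of $y^\nu/w_q$. Then $y^\nu=w_q\sigma$ with $\sigma\in\A$ and $\sigma(0)=0$. So $F=w_q^d\,(u+\sum b_k\sigma^{d-k})$ is normal.
\end{proof}

In general, write $\widehat F=\sum_{\beta\in B}F_\beta(w)y^\beta$ with all $F_\beta\neq0$. The set $B$ is nonempty by Lemma \ref{lem-class} (a). By Dickson's lemma, it has finitely many minimal elements $\beta_1,\ldots,\beta_r$ for the product order. Say that $\beta_1\cdot v(y)$ is least, and apply Lemma \ref{lem-toric} to the $\beta_j-\beta_1$. By Lemma \ref{lem-class} (b), we get $F=(y')^{\beta_1\alpha}G$ with $G\in\A$, and
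$$\widehat G(0,w,w')=\sum_{\beta\in B,\ \beta\alpha=\beta_1\alpha}F_\beta(w)\prod_{i>p'}(c_i+w_i')^{\beta^{(i)}},$$
where $\beta^{(i)}$ is the $i$-th entry of $\beta$. Only minimal elements of $B$ occur in this sum. Since $\alpha_1,\ldots,\alpha_{p'}$ are independent, each of them is determined by its entries of index $i>p'$. The sum is therefore nonzero.

If there is no disc variable, $G$ is a unit. Otherwise, the claim applies to $G$ after a linear change of the disc variables.
\end{proof}

\subsection{Proof of Theorem B} We use the following removable singularity theorem, in which $\mathcal H^k$ denotes Hausdorff measure.

\begin{fact}[\cite{Shiffman}]\label{fact-Shiffman}
Let $E$ be a closed subset of a complex manifold $Y$ with $\mathcal H^{2d-1}(E)=0$. If $X$ is a closed analytic subset of $Y\setminus E$ of pure dimension $d$, then its closure in $Y$ is analytic.
\end{fact}

\begin{proof}[Proof of Theorem \ref{thmB}]
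Let $d=\dim X\geq1$. For each $\eps$, let $\mathcal F_\eps\subset\mathcal R_\eps$ be a finite set as in the statement. Let $X^\circ$ be the set of points of $X\cap\mathcal O$ near which $X$ coincides with the zero set of $\mathcal F_\eps$ for every $\eps$. It is dense in $X$.

Call a subset of $\C^n$ {\em small} if its closure in $(\mathbb P^1)^n$ meets $(\mathbb P^1)^n\setminus\C^n$ in a set of $\mathcal H^{2d-1}$-measure zero. It is enough to show that $X^\circ$ is small. Indeed, the closure of $X$ is then analytic by Fact \ref{fact-Shiffman}, and algebraic by Chow's theorem.

Assume that $X^\circ$ is not small. Subsets and finite unions of small sets are small, so some ultrafilter $\mathcal U$ on $X^\circ$ contains no small set. Let ${}^\ast\C$ be the corresponding ultrapower, and let $z\in{}^\ast\C^n$ be the class of the inclusion map. We choose signs and local coordinates on $(\mathbb P^1)^n$ as follows.
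\begin{itemize}
\item If $z_i$ is infinite, choose $\eps_i$ so that the argument of $z_i^{\eps_i}$ has standard part in $(-\pi/2,\pi/2]$. Use the sector variable $y_i=1/(z_i^{\eps_i})$.
\item If $z_i$ is finite with standard part $a_i$, set $\eps_i=+1$. Use the disc variable $w_i=z_i-a_i$.
\end{itemize}
In these coordinates, $z$ becomes a point $x$ whose directions $\theta_i$ lie in $[-\pi/2,\pi/2)$. By (\ref{eq-psi}), each $F\in\mathcal F_\eps$ becomes an element $G_F$ of $\A$ after multiplication by a monomial in the $y_i$ and in those $w_i$ with $a_i\in\Z$. This monomial does not vanish on $\mathcal O$.

By Proposition \ref{prop-normal}, there is a chart $(\phi,x')$ at $x$ which makes all the $G_F$ normal. A nonzero normal germ does not vanish at $x'$, whereas $G_F(x)=0$. Hence $G_F\circ\phi=0$ for all $F\in\mathcal F_\eps$.

Let $D'$ be a sufficiently small domain for $\phi$, and let $\Phi:D'\to\C^n$ be $\phi$ written in the coordinates $z_i$. As $\phi(x')=x$, the set $\Phi(D')\cap X^\circ$ belongs to $\mathcal U$. In particular some point of $D'$ is sent into $X^\circ$. Near this point, $\Phi$ takes its values in the zero set of $\mathcal F_\eps$, hence in $X$. Since $\Phi$ is an immersion, $\dim D'\leq d$.

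The map $\Phi$ extends to a Lipschitz map from $\overline{D'}$ to $(\mathbb P^1)^n$. Each $y_i$ is a monomial in $y'$ times a unit, so only the faces $\{y'_k=0\}$ are sent to infinity. These faces have real dimension at most $2d-2$. Hence $\Phi(D')$ is small, which contradicts the choice of $\mathcal U$.
\end{proof}

\section{The theorems about transcendence}

\subsection{Proof of Theorem C} Set $K=\C(\{t\})$ and fix $m\geq1$. We work in the field of germs of functions which are meromorphic on a punctured disc around $0$. For $\eps\in\{\pm1\}^n$, let $Y^\eps$ be the tuple with entries
$$Y^\eps_{i,k}=(\eps_i)^k\,\psi^{(k)}(f_i^{\eps_i}),\qquad i\leq n,\ 1\leq k\leq m .$$
Let $\widehat Y$ be the tuple of formal series $\widehat\psi_k(f_i)\in\C((t))$, and let $\mathfrak p$ be the ideal of polynomials over $K$ which vanish at $\widehat Y$. We shall prove that $\mathfrak p=0$.

This is enough. Indeed, along a ray on which no $f_i$ is asymptotically negative real, the tuple $(\psi^{(k)}(f_i))$ has asymptotic expansion $\widehat Y$. So every relation between its entries belongs to $\mathfrak p$.

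For a direction $\theta$, let $I(\theta)$ be the set of indices $i$ such that the leading term of $f_i$ is purely imaginary on the ray $\arg t=\theta$. We call $\theta$ a {\em Stokes direction} if $I(\theta)\neq\emptyset$. There are finitely many of them modulo $2\pi$, and every index belongs to some $I(\theta)$. If $\theta$ is not a Stokes direction, let $\eps_i(\theta)$ be the sign of the real part of the leading term of $f_i$ on the ray.

\begin{lem}\label{lem-ideal}
Let $\theta$ not be a Stokes direction and let $\eps=\eps(\theta)$. Then the ideal of relations of $Y^\eps$ over $K$ is $\mathfrak p$. Moreover, every nonzero element of $K[Y^\eps]$ is asymptotic to some $ct^N$, with $c\neq0$, on a sector around $\theta$.
\end{lem}

\begin{proof}
By (\ref{eq-psi}) and Lemma \ref{lem-subst}, we have $K[Y^\eps]\subset\A_{1,0,\theta}[1/t]$. By Lemma \ref{lem-class} (a), Taylor expansion embeds this ring into $\C((t))$.

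The right-hand side of (\ref{eq-reflection}) is exponentially small on the imaginary axis, so $(-1)^k\widehat\psi_k(1-z)=\widehat\psi_k(z)$. The expansion of $Y^\eps$ is therefore $\widehat Y$, whatever the signs are. Finally, a relation which holds on a sector holds on a punctured disc by analytic continuation.
\end{proof}

Let $W$ be the set of $b\in K^{nm}$ such that translation by $b$ maps $\mathfrak p$ into itself. It is stable under addition. If $b\in W$ and $P\in\mathfrak p$, the polynomial $P(\widehat Y+sb)$ in $s$ vanishes on $\N$, hence identically. So $W$ is a $K$-linear subspace. If $W=K^{nm}$, then every $P\in\mathfrak p$ vanishes on $\widehat Y+K^{nm}$, and $\mathfrak p=0$.

For each equivalence class, choose a function $h$ as in (\ref{eq-class}). These functions generate a finitely generated torsion-free subgroup of $K/\C\{t\}$. Let $h_1,\ldots,h_r\in K$ represent a basis of it, and set $\tau_l=\ee(h_l)$. Then
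$$\ee(f_i)=u_i\,\tau^{\chi_i}\quad\text{with } u_i\in K^\ast\text{ and }\chi_i\in\Z^r\setminus\{0\}.$$

\begin{lem}\label{lem-Stokes}
Let $\theta_0$ be a Stokes direction, and let $\eps=\eps(\theta)$ for $\theta$ slightly smaller than $\theta_0$. For indeterminates $T=(T_1,\ldots,T_r)$, define
$$\Delta_{i,k}(T)=\eps_i\,c_k(u_iT^{\chi_i})\ \text{ if } i\in I(\theta_0),\qquad\Delta_{i,k}(T)=0\ \text{ otherwise.}$$
Then $\Delta(\xi)\in W$ for every $\xi\in(K^\ast)^r$ at which $\Delta$ is defined.
\end{lem}

\begin{proof}
We first show that $\tau_1,\ldots,\tau_r$ are algebraically independent over $K(Y^\eps)$. Consider a nonempty finite sum $\sum a_\chi\tau^\chi$ with nonzero $a_\chi\in K[Y^\eps]$. For $\chi\neq\chi'$, the function $\sum_l(\chi_l-\chi'_l)h_l$ has a pole. So on all but finitely many rays, $|\tau^{\chi-\chi'}|$ tends to $0$ or to $\infty$ faster than any power of $|t|$. By Lemma \ref{lem-ideal}, one term of the sum dominates the others on a suitable ray near $\theta$. The sum is therefore nonzero.

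Let $\eps'=\eps(\theta')$ for $\theta'$ slightly larger than $\theta_0$. The signs $\eps$ and $\eps'$ differ exactly on $I(\theta_0)$, so (\ref{eq-reflection}) gives $Y^{\eps'}=Y^\eps+\Delta(\tau)$. Let $P\in\mathfrak p$. By Lemma \ref{lem-ideal} for $\theta'$, we have $P(Y^\eps+\Delta(\tau))=0$. By the previous paragraph, the rational function $P(Y^\eps+\Delta(T))$ is zero. Now set $T=\xi$ and use Lemma \ref{lem-ideal} for $\theta$: the translate of $P$ by $\Delta(\xi)$ lies in $\mathfrak p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Assume that a nonzero linear form, with coefficients $a_{i,k}\in K$, vanishes on $W$. Choose an index $i_0$ with some $a_{i_0,k}\neq0$, and a Stokes direction $\theta_0$ with $i_0\in I(\theta_0)$. By Lemma \ref{lem-Stokes},
\begin{equation}\label{eq-poles}
\sum_{i\in I(\theta_0)}\sum_{k=1}^m\eps_i\,a_{i,k}\,c_k(u_iT^{\chi_i})=0\quad\text{in } K(T).
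\end{equation}
The equivalence class $J$ of $i_0$ is contained in $I(\theta_0)$. Write it as in (\ref{eq-class}), and write $\ee(h)=u\tau^\chi$. The terms of (\ref{eq-poles}) with $i\in J$ add up to $\rho(uT^\chi)$, where
$$\rho(S)=\sum_{i\in J}\sum_{k=1}^m\eps_i\,a_{i,k}\,c_k\big(\ee(r_i)S^{n_i}\big)\in K(S).$$

We claim that $\rho$ has no pole at a root of unity $\zeta$. Otherwise, $\rho(uT^\chi)$ has a pole along a component $H$ of the hypersurface $uT^\chi=\zeta$ in the torus over $K^{alg}$. By (\ref{eq-poles}), we have $u_jT^{\chi_j}=1$ on $H$ for some $j\notin J$. As $H$ is a coset of a subtorus of codimension one, $A\chi_j=B\chi$ for some nonzero integers $A$ and $B$. Evaluating on $H$, we find
$$\ee(Af_j-Bh)=u_j^Au^{-B}=\zeta^{-B}.$$
So $Af_j-Bh$ is a rational constant, which contradicts $j\notin J$. This proves the claim.

Let $k$ be the largest integer such that $a_{i,k}\neq0$ for some $i\in J$. For $x_0\in\Q$, expand $\rho(\ee(x))$ in powers of $x-x_0$, with coefficients in $K$. By the claim, the coefficient of $(x-x_0)^{-k-1}$ vanishes, that is,
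$$\sum_{i\in J}\eps_i\,a_{i,k}\,n_i^{-k-1}\,\mathbf 1_{A_i}(x_0)=0 .$$
The functions $\mathbf 1_{A_i}$ are thus linearly dependent over $K$, and hence over $\Q$. This contradicts $\Gamma$-independence. Therefore $W=K^{nm}$ and $\mathfrak p=0$.
\end{proof}

\begin{cor}\label{cor-AL}
Let $f_1,\ldots,f_n$ be $\Gamma$-independent rational functions on an irreducible algebraic curve $C$. Then the functions $\psi^{(k)}(f_i)$, for $k\geq1$, are algebraically independent over $\C(C)$.
\end{cor}

\begin{proof}
We use induction on $n$. Let $t$ be a local parameter at a pole of $f_1$ on the smooth projective model of $C$, and let $I$ be the set of indices $i$ such that $f_i$ has a pole there. The $\psi^{(k)}(f_j)$ with $j\notin I$ lie in $\C(\{t\})$, and they are independent over $\C(C)$ by induction. The $\psi^{(k)}(f_i)$ with $i\in I$ are independent over $\C(\{t\})$ by Theorem \ref{thmC}.
\end{proof}

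\subsection{Proof of Theorem A} Let $X\subset\C^n$ be an irreducible closed analytic set on which no coordinate is constant. We say that $X$ is {\em degenerate} if a local parametrization of $X$ at a smooth point is degenerate, and we define $T_m^\eps(X)$ in the same way. Since $X$ is irreducible, neither depends on the parametrization.

\begin{lem}\label{lem-component}
Let $f$ be degenerate and fix $\eps$. There is a degenerate $X\supset f(U)$ such that $X\cap\mathcal O$ is an irreducible component of the zero set of finitely many elements of $\mathcal R_\eps$.
\end{lem}

\begin{proof}
By Proposition \ref{prop-signs}, there is $m$ with $T^\eps_m(f)<nm+\rk(f)$. Take generators for the ideal of relations between the $f_i$ and the $\psi^{(k)}(f_i^{\eps_i})$ with $1\leq k\leq m$, and view them as elements of $\mathcal R_\eps$. Multiplying them by a large power of $\prod_i1/\Gamma(z_i^{\eps_i})$ makes them entire, without changing their zeros in $\mathcal O$.

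Let $X$ be an irreducible component of the zero set of these entire functions which contains $f(U)$. No coordinate is constant on $X$, and the relations hold on $X$. Hence
$$T^\eps_m(X)\leq T^\eps_m(f)<nm+\rk(f)\leq nm+\dim X,$$
and $X$ is degenerate by Proposition \ref{prop-signs}.
\end{proof}

\begin{theorem}\label{theorem-free}
If $f_1,\ldots,f_n$ are $\Gamma$-independent, then $f$ is not degenerate.
\end{theorem}

\begin{proof}
Assume that $f$ is degenerate. By Lemma \ref{lem-component}, $f(U)$ is contained in a degenerate set $X$, and we choose one of maximal dimension. Apply the lemma, for each $\eps$, to a local parametrization of $X$. The set it produces contains $X$, so it equals $X$ by maximality. Thus $X$ satisfies the hypothesis of Theorem \ref{thmB}, and $X$ is algebraic.

Every relation $z_i=az_j+b$ on $X$ also holds for $f$. So the coordinate functions are $\Gamma$-independent on $X$. Choose a point of $X$ outside the countably many hyperplanes $z_i=az_j+b$, with $a,b\in\Q$, which do not contain $X$. Choose a second point of $X$ which differs from the first in every coordinate, and an irreducible algebraic curve $C\subset X$ through both. The coordinates are nonconstant on $C$ and satisfy the same relations $z_i=az_j+b$ as on $X$. They are therefore $\Gamma$-independent on $C$.

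Take $\eps=(+1,\ldots,+1)$. By Corollary \ref{cor-AL} and Proposition \ref{prop-signs},
$$nm+1=T^\eps_m(C)\leq T^\eps_m(X)\leq(n-1)m+O(1).$$
This is impossible for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Theorem \ref{theorem-free}, the forms $\omega_\Gamma(f_i)$ are a basis of a free $\D$-module $E$. By (\ref{eq-Lie}), the contact forms $\omega_{\Gamma^{(k)}}(f_i)$ are an $M$-basis of $E$. The $M$-span of the $\eta(g_l)$ is a finite-dimensional $\D$-submodule of $\Omega$, so its elements are torsion and it meets $E$ trivially. By Fact \ref{fact-Ax}, the $nm+s$ forms
$$\omega_{\Gamma^{(k)}}(f_i)\ \ (i\leq n,\ 0\leq k<m)\qquad\text{and}\qquad\eta(g_l)\ \ (l\leq s)$$
are therefore $M$-linearly independent.

These forms lie in the span of the differentials of the functions listed in the theorem. On this span, the gradient map has rank $\rk(f,g)$ and kills all of them. The inequality follows.

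Conversely, let the $f_i$ be nonconstant but not $\Gamma$-independent. By Lemma \ref{lem-converse} and Lemma \ref{lem-dichotomy} (b), the transcendence degree is at most $(n-1)m+O(1)$.
\end{proof}

\section{Applications}

\subsection{Atypical intersections} Let $\Lambda_m\subset\C^n\times\C^{nm}$ be the graph of the map $z\mapsto(\Gamma^{(k)}(z_i))_{i\leq n,\,0\leq k<m}$. It has codimension $nm$.

\begin{cor}\label{cor-atypical}
Let $V\subset\C^n\times\C^{nm}$ be an algebraic variety, and let $Z$ be an irreducible component of $V\cap\Lambda_m$ with $\dim Z>\dim V-nm$. Then either some $z_i$ is constant on $Z$, or $Z$ satisfies an equation $z_i=az_j+b$ with $i\neq j$, $a\in\Q^\ast$ and $b\in\Q$.
\end{cor}

\begin{proof}
Otherwise the coordinates of a local parametrization of $Z$ are $\Gamma$-independent, and Theorem \ref{thmA} gives $\dim V\geq nm+\dim Z$.
\end{proof}

\subsection{H\"older's theorem for several arguments} From now on, all functions depend on one variable $z$. We use a theorem of Kolchin \cite[Chapter II]{Kolchin}: if a finite tuple has differential transcendence degree $\delta$ over $\C(z)$, then its derivatives of order less than $m$ have transcendence degree $\delta m+O(1)$.

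\begin{cor}\label{cor-dtd}
If $f_1,\ldots,f_n$ are $\Gamma$-independent, then $f_1,\ldots,f_n,\Gamma(f_1),\ldots,\Gamma(f_n)$ have differential transcendence degree at least $n$ over $\C(z)$.
\end{cor}

\begin{proof}
By the chain rule, $\Gamma^{(k)}(f_i)$ is a rational function of the derivatives of order at most $k$ of $f_i$ and $\Gamma\circ f_i$. Theorem \ref{thmA} then gives $\delta m+O(1)\geq nm$.
\end{proof}

\begin{cor}\label{cor-Holder}
Let $f_1,\ldots,f_n$ be nonconstant differentially algebraic functions. Then $\Gamma(f_1),\ldots,\Gamma(f_n)$ are differentially independent over $\C(z)$ if and only if $f_1,\ldots,f_n$ are $\Gamma$-independent.
\end{cor}

\begin{proof}
The condition is sufficient by Corollary \ref{cor-dtd}. Suppose that it fails. The $f_i$ and all their derivatives generate a field of finite transcendence degree. By Lemma \ref{lem-converse} and Lemma \ref{lem-dichotomy} (b), the derivatives of order less than $m$ of the $\Gamma\circ f_i$ have transcendence degree at most $(n-1)m+O(1)$. So the $\Gamma\circ f_i$ are differentially dependent.
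\end{proof}

For instance, $\Gamma(z)$, $\Gamma(2z)$, $\Gamma(\sqrt2\,z)$, $\Gamma(z^2)$, $\Gamma(e^z)$ and $\Gamma(\log z)$ are differentially independent over $\C(z)$.

\subsection{Iterates and inverse branches} In the last two applications, the arguments may themselves be differentially transcendental.

\begin{cor}\label{cor-iterates}
The iterates $\Gamma,\Gamma^{\circ2},\ldots,\Gamma^{\circ n}$, viewed as analytic functions on $(0,\infty)$, are differentially independent over $\C(z)$.
\end{cor}

\begin{proof}
Take $f_i=\Gamma^{\circ(i-1)}$ near a positive real number. If two of the $f_i$ were equivalent, some iterate $\Gamma^{\circ k}$ with $k\geq1$ would be a nonconstant affine function on $(0,\infty)$. This is impossible since $\Gamma(1)=\Gamma(2)$. Hence Corollary \ref{cor-dtd} applies, and the functions occurring in it are $z,\Gamma,\ldots,\Gamma^{\circ n}$.
\end{proof}

The algebraic independence of distinct solutions of Lambert's equation $we^w=z$ is proved in \cite{JK}. For the Gamma function, the independence extends to all derivatives.

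\begin{cor}\label{cor-inverse}
Distinct holomorphic solutions $W_1(z),\ldots,W_n(z)$ of the equation $\Gamma(w)=z$ on a common domain are differentially independent over $\C(z)$.
\end{cor}

\begin{proof}
The $W_i$ are nonconstant. If $W_i=aW_j+b$, then $\Gamma(ax+b)=\Gamma(x)$ identically. The map $x\mapsto ax+b$ then permutes the poles $0,-1,-2,\ldots$ of $\Gamma$, so $a=1$, $b=0$ and $i=j$. Thus the $W_i$ are $\Gamma$-independent. Since $\Gamma(W_i)=z$ for all $i$, Corollary \ref{cor-dtd} shows that $W_1,\ldots,W_n$ have differential transcendence degree $n$ over $\C(z)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ax} J. Ax, On Schanuel's conjectures, {\em Ann. of Math.} 93 (1971), 252--268.

\bibitem{BM} E. Bierstone and P. Milman, Resolution of singularities in Denjoy-Carleman classes, {\em Selecta Math.} 10 (2004), 1--28.

\bibitem{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, A differential approach to Ax-Schanuel, I, arXiv preprint, 2021.

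\bibitem{DVP} L. Di Vizio and F. Pellarin, The Carlitz module and a differential Ax-Lindemann-Weierstrass theorem for the Euler gamma function, arXiv preprint, 2025.

\bibitem{DS} L. van den Dries and P. Speissegger, The field of reals with multisummable series and the exponential function, {\em Proc. London Math. Soc.} 81 (2000), 513--565.

\bibitem{Elliott} G. A. Elliott, On totally ordered groups, and $K_0$, in {\em Ring theory (Waterloo, 1978)}, Lecture Notes in Math. 734, Springer, 1979, 1--49.

\bibitem{EP} S. Eterovi\'c and A. Padgett, Some equations involving the gamma function, arXiv preprint, 2023.

\bibitem{EPZ} S. Eterovi\'c, A. Padgett and R. Zhao, Bialgebraic varieties of the Gamma function, arXiv preprint, 2025.

\bibitem{Hardouin} C. Hardouin, Hypertranscendance des syst\`emes aux diff\'erences diagonaux, {\em Compos. Math.} 144 (2008), 565--581.

\bibitem{HS} C. Hardouin and M. F. Singer, Differential Galois theory of linear difference equations, {\em Math. Ann.} 342 (2008), 333--377.

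\bibitem{Holder} O. H\"older, Ueber die Eigenschaft der Gammafunction keiner algebraischen Differentialgleichung zu gen\"ugen, {\em Math. Ann.} 28 (1886), 1--13.

\bibitem{JK} R. Jaoui and J. Kirby, Integration in finite terms and exponentially algebraic functions, arXiv preprint, 2025.

\bibitem{Johnson} J. Johnson, K\"ahler differentials and differential algebra, {\em Ann. of Math.} 89 (1969), 92--98.

\bibitem{Kolchin} E. R. Kolchin, {\em Differential algebra and algebraic groups}, Academic Press, 1973.

\bibitem{Miller} C. Miller, Exponentiation is hard to avoid, {\em Proc. Amer. Math.\ Soc.} 122 (1994), 257--259.

\bibitem{MPT} N. Mok, J. Pila and J. Tsimerman, Ax-Schanuel for Shimura varieties, {\em Ann. of Math.} 189 (2019), 945--978.

\bibitem{PSp} A. Padgett and P. Speissegger, Definability of complex functions in o-minimal structures, arXiv:2506.15119.

\bibitem{PStar} Y. Peterzil and S. Starchenko, Complex analytic geometry and analytic-geometric categories, {\em J. Reine Angew. Math.} 626 (2009), 39--74.

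\bibitem{PT} J. Pila and J. Tsimerman, Ax-Schanuel for the $j$-function, {\em Duke Math. J.} 165 (2016), 2587--2605.

\bibitem{vdPS} M. van der Put and M. F. Singer, {\em Galois theory of linear differential equations}, Springer, 2003.

\bibitem{RSS} J.-P. Rolin, F. Sanz and R. Sch\"afke, Quasi-analytic solutions of analytic ordinary differential equations and o-minimal structures, {\em Proc. London Math. Soc.} 95 (2007), 413--442.

\bibitem{RS} J.-P. Rolin and T. Servi, Quantifier elimination and rectilinearization theorem for generalized quasianalytic algebras, {\em Proc. London Math. Soc.} 110 (2015), 1207--1247.

\bibitem{RSW} J.-P. Rolin, P. Speissegger and A. J. Wilkie, Quasianalytic Denjoy-Carleman classes and o-minimality, {\em J. Amer. Math. Soc.} 16 (2003), 751--777.

\bibitem{Rosenlicht} M. Rosenlicht, On Liouville's theory of elementary functions, {\em Pacific J. Math.} 65 (1976), 485--492.

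\bibitem{Shiffman} B. Shiffman, On the removal of singularities of analytic sets, {\em Michigan Math. J.} 15 (1968), 111--120.

\end{thebibliography}

\end{document}
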